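\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,a4wide,enumerate}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\h}{\mathfrak h}
\newcommand{\g}{\mathfrak g}
\newcommand{\LL}{\mathcal L}
\newcommand{\UU}{\mathcal U}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\newtheorem{thm}{Theorem}
\newtheorem{conj}{Conjecture}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{conv}{Conventions}

\begin{document}
\title{Odd derivations, finite-dimensional motives and double EPW sextics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Chow motive is finite-dimensional in the sense of Kimura and O'Sullivan if and only if it is Schur-finite and none of its realizations has a non-zero odd derivation. The projector onto the even part is obtained by averaging over the odd directions of a general linear supergroup. Assuming the Lefschetz standard conjecture, we show that the first condition always holds, so that odd derivations are the only obstruction. Under the same assumption, all smooth double EPW sextics have finite-dimensional motive.
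\end{abstract}
\maketitle

\section*{Introduction}

The Chow ring of a hyperK\"ahler variety is expected to contain large subrings on which rational and homological equivalence agree. The model is the theorem of Beauville and Voisin for K3 surfaces \cite{BV}. For zero-cycles on double EPW sextics, a result of this kind is due to Laterveer and Vial \cite{LV}. Passing from a variety to all its powers brings in one more relation, which says that a large exterior power of the motive vanishes. For a K3 surface, Yin \cite{Yin} showed that this is the only relation missing from Voisin's conjecture on powers. This paper is about that relation.

\subsection{The Kimura--O'Sullivan conjecture}
A motive $M$ is \emph{finite-dimensional} if $M=M^+\oplus M^-$, where some exterior power of $M^+$ and some symmetric power of $M^-$ vanish. It is \emph{Schur-finite} if some Schur functor annihilates it.

\begin{conj}[Kimura--O'Sullivan \cite{Kim,AK}]\label{conj}
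Every Chow motive is finite-dimensional.
\end{conj}

The conjecture holds for motives of abelian type, and a recent preprint \cite{OAI} treats surfaces with $p_g=0$. The case of cubic fourfolds is recorded as open in \cite{MR}. Finite-dimensional objects of a tensor category are Schur-finite, but the converse fails in general \cite{Maz}. Our main result identifies the difference.

Let $\langle M\rangle$ be the full subcategory generated by $\one$ and $M$ under sums, summands, tensor products and duals. A \emph{realization} of $M$ is a $\Q$-linear tensor functor $E$ from $\langle M\rangle$ to finite-dimensional super vector spaces over a field of characteristic zero. For $M=\h(X)$, this is a $\mathbb Z/2$-graded Weil cohomology on the powers of $X$. An \emph{odd derivation} of $E$ is a family of odd endomorphisms $Q_N$ of $E(N)$, natural in $N$, with
\[Q_{N\otimes N'}=Q_N\otimes1+1\otimes Q_{N'}.\]
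Geometrically, it is an odd cohomology operation that obeys the Leibniz rule and commutes with all correspondences, like the Bockstein with finite coefficients.

\begin{thm}\label{main}
A Chow motive is finite-dimensional if and only if it is Schur-finite and none of its realizations has a non-zero odd derivation.
\end{thm}

This is unconditional, and holds in any rigid tensor category as in the conventions below. The closest earlier criterion known to us characterizes finite-dimensionality by the algebraicity of the even K\"unneth projector together with nilpotence on all powers (Andr\'e--Kahn \cite{AK}, Jannsen \cite{Jan}). Theorem~\ref{main} does not assume that any cycle exists: the projector is constructed. Its proof combines O'Sullivan's super fibre functors \cite{OS} with an algebraic form of Berezin integration, which appears in Gorelik's work \cite{Gor}.

The other results are conditional. We denote by (B) the Lefschetz standard conjecture for all smooth complex projective varieties. It is a special case of the Hodge conjecture.

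\begin{thm}\label{cond}
Assume \textup{(B)}. A smooth complex projective variety $X$ has finite-dimensional motive if and only if no realization of $\h(X)$ has a non-zero odd derivation.
\end{thm}

What has to be added to Theorem~\ref{main} is Schur-finiteness. Ayoub \cite{AyC} approaches it through a conservativity conjecture for nearby cycles. The hypothesis (B), by contrast, concerns only cohomology classes.

\subsection{Double EPW sextics}
The relation behind Theorem~\ref{cond} settles some cases directly.

\begin{thm}\label{epw}
Assume \textup{(B)}. Every smooth double EPW sextic $X$ satisfies $\bigwedge^{325}\h(X)=0$. In particular, every homologically trivial self-correspondence of a power of $X$ is nilpotent.
\end{thm}

The passage from cohomology to rational equivalence uses Voisin's method of spreading cycles over a linear system \cite{Voi}. That method controls only a few factors, far fewer than the Betti number. We therefore make a motive of fixed rank appear in a degeneration of a much larger family, and separate it from the rest by monodromy. Splitting the determinant of cohomology in this way is inspired by Laumon's method of stationary phase \cite{Lau}.

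We fall short of two natural goals. We cannot remove (B) from Theorem~\ref{epw}. Nor can we exclude odd derivations in general, so we do not deduce Conjecture~\ref{conj} from (B).

\begin{conv}
Varieties are defined over $\C$. Chow groups have rational coefficients, except in Section~\ref{s2}, where we use $\overline\Q$; this does not affect the vanishing of a cycle. The functor $\h$ is contravariant. A \emph{rigid tensor category} is an essentially small, $\Q$-linear, pseudo-abelian, rigid symmetric monoidal category with $\End(\one)=\Q$. We write $M^{r,s}=M^{\otimes r}\otimes(M^\vee)^{\otimes s}$. A \emph{diagram} is a morphism between such objects built from permutations, evaluations and coevaluations.
\end{conv}

\section{Odd derivations and finite-dimensionality}\label{s1}

In this section $M$ is an object of a rigid tensor category.

\subsection{Realizations}
We use the following extension of Deligne's theorem \cite{DelT} to categories that need not be abelian.

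\begin{theorem}[O'Sullivan {\cite[\S10]{OS}}]\label{os}
Consider an essentially small, $\Q$-linear, rigid symmetric monoidal category whose objects are Schur-finite. Assume that $\one\ne0$ and that the tensor product of two non-zero morphisms is non-zero. Then the category has a faithful tensor functor to super vector spaces over a field of characteristic zero.
\end{theorem}

\begin{corollary}\label{enough}
Let $M$ be Schur-finite. An endomorphism in $\langle M\rangle$ that vanishes in every realization is nilpotent. In particular, realizations exist, and an object that vanishes in all of them is zero.
\end{corollary}

\begin{proof}
All objects of $\langle M\rangle$ are Schur-finite \cite{DelT,Maz}. Let $f$ be an endomorphism that is not nilpotent. By rigidity $f^N$ is a contraction of $f^{\otimes N}$, so no tensor power of $f$ vanishes. Choose a tensor ideal $I$ maximal among those containing no tensor power of $f$.

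If $g,g'\notin I$, then both $I+(g)$ and $I+(g')$ contain a tensor power of $f$. So does $I+(g\otimes g')$, whence $g\otimes g'\notin I$. Theorem~\ref{os}, applied to $\langle M\rangle/I$, gives a realization with $E(f)\ne0$.
\end{proof}

We now parametrize the realizations of a given dimension $(m|n)$. The construction is a variant of the equivariant algebras used by O'Sullivan. Put
\[V=\Q^{m|n},\qquad G_0=\mathrm{GL}_m\times \mathrm{GL}_n,\qquad
\g=\mathfrak{gl}(m|n)=\g_-\oplus\g_0\oplus\g_+ .\]
Here $\g_\pm$ are the two off-diagonal blocks, and $\g_1=\g_-\oplus\g_+$ is the odd part. Tensor product makes
\[F=\bigoplus_{r,s}\Hom(M^{r,s},\one)\otimes V^{r,s}\]
into a superalgebra. Let $A$ be its quotient by the relations
\[(f\circ\delta(M))\otimes y=f\otimes\delta(V)y,\]
where $\delta$ runs through the diagrams. Since permutations are diagrams, $A$ is supercommutative. On both $F$ and $A$, the group $G_0$ acts rationally and $\g$ acts by superderivations.

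\begin{lemma}\label{points}
A homomorphism $x\colon A\to L$ to a field amounts to a realization $E_x$ with $E_x(M)=V_L$. If $0\ne\xi\in\g_1\otimes L$ satisfies $x(\xi a)=0$ for all odd $a\in A$, then $E_x$ has a non-zero odd derivation.
\end{lemma}

\begin{proof}
The homomorphism $x$ assigns to each $f\colon M^{r,s}\to\one$ an even linear form $E_x(f)$ on $V_L^{r,s}$, compatibly with tensor products and diagrams. By duality, every morphism between objects $M^{r,s}$ corresponds to such an $f$. Composition then corresponds to a tensor product precomposed with a diagram. So these data are exactly a tensor functor, which extends to sums and summands.

The condition on $\xi$ says that $E_x(f)\circ\xi=0$ for all $f$. Equivalently, the action of $\xi$ on the spaces $V_L^{r,s}$ commutes with the images of all morphisms. This action is the required derivation.
\end{proof}

\subsection{Averaging over the odd directions}
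Put $D=2mn$. Choose a basis $\xi_1,\dots,\xi_{mn}$ of $\g_-$ and a basis $\xi_{mn+1},\dots,\xi_D$ of $\g_+$. Let $X_-$ and $X_+$ be the products of the elements of these bases, and set
\[v=X_-X_+=\xi_1\cdots\xi_D\in U(\g).\]
The next lemma is known (\emph{cf.} \cite{Gor}); we include the short proof.

\begin{lemma}\label{ber}
If a vector $w$ of a $\g$-module is annihilated by $\g_0$, then $vw$ is annihilated by $\g$.
\end{lemma}

\begin{proof}
Let $P=U(\g)\otimes_{U(\g_0+\g_+)}\Q$. As a vector space it is the exterior algebra on $\g_-$, and $\g_+$ lowers the degree. Let $\phi\in P^*$ be the projection to the top degree. Then $\g_+\phi=0$, and $\g_0$ acts on $\phi$ by the character $\det\g_+$. Moreover $\phi$ freely generates $P^*$ over $U(\g_-)$. Hence $P^*$ is the module induced from this character of $\g_0+\g_+$. The element $X_-\phi$ is, up to sign, the augmentation $P\to\Q$, so it is $\g$-invariant.

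The vector $X_+w$ is also annihilated by $\g_+$ and has character $\det\g_+$. So there is a map of $\g$-modules sending $\phi$ to $X_+w$, and it sends $X_-\phi$ to $\pm vw$.
\end{proof}

Let $\varepsilon\in\End(V)=V^{1,1}$ be the parity operator, equal to $1$ on the even part and to $-1$ on the odd part.

\begin{proposition}\label{key}
Assume that no realization in which $M$ has dimension $(m|n)$ has a non-zero odd derivation. Then there is $\sigma\in\End(M)$ such that $E(\sigma)=\varepsilon$ for every such realization $E$.
\end{proposition}

\begin{proof}
Let $J\subset A$ be the ideal generated by the odd elements. Each $\xi_i$ maps $J^r$ into $J^{r-1}$, while $\g_0$ preserves $J^r$. Consider
\[\lambda\colon J^D\to A/J,\qquad a\mapsto va \bmod J.\]
By the Leibniz rule, $\lambda$ is $A$-linear, and for odd $b_1,\dots,b_D$ we have
\[\lambda(b_1\cdots b_D)=\pm\det(\xi_ib_j).\]
The map $\lambda$ depends on $\xi_1,\dots,\xi_D$ in an alternating way, because their brackets lie in $\g_0$. As $G_0$ acts trivially on $\det\g_1$, the map $\lambda$ is $G_0$-equivariant.

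Let $x\colon A/J\to L$ be the quotient by a maximal ideal. By Lemma~\ref{points} and the hypothesis, the $D$ maps $b\mapsto x(\xi_ib)$ on the odd part of $A$ are linearly independent over $L$. So one of the above determinants does not vanish at $x$. The image of $\lambda$ is thus an ideal contained in no maximal ideal, and $\lambda$ is surjective.

Since $G_0$ is reductive, there is an even $G_0$-invariant $a\in J^D$ with $\lambda(a)=1$, and $a$ lifts to an even $G_0$-invariant $\tilde a\in F$. The operator $\varepsilon$ is $G_0$-invariant too. By Lemma~\ref{ber}, the even element
\[z=v(\tilde a\otimes\varepsilon)\in F\otimes V^{1,1}\]
is $\g$-invariant. Expand its image in $A\otimes V^{1,1}$ by the Leibniz rule. If some $\xi_i$ acts on $\varepsilon$, then fewer than $D$ of them act on $a$, and the term lies in $J\otimes V^{1,1}$. Therefore
\begin{equation}\label{z}
z\equiv 1\otimes\varepsilon\quad\text{in }(A/J)\otimes V^{1,1}.
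\end{equation}

Write $z=\sum f_i\otimes y_i$, where the $f_i\colon M^{r_i,s_i}\to\one$ are linearly independent and $y_i\in V^{r_i,s_i}\otimes V^{1,1}$. Each $y_i$ is $\g$-invariant. By the first fundamental theorem for $\mathfrak{gl}(m|n)$ \cite{Ser,BR}, invariant tensors are linear combinations of diagrams. So $y_i=\delta_i(V)(1)$ for such a combination $\delta_i$. Set
\[\sigma=\sum_i(f_i\otimes\mathrm{id})\circ\delta_i(M)\ \in\ \Hom(\one,M^{1,1})=\End(M).\]
For every $x\colon A\to L$ we have $E_x(\sigma)=(x\otimes\mathrm{id})(z)$, which is $\varepsilon$ by \eqref{z}.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Suppose that $M=M^+\oplus M^-$ is finite-dimensional. Then $M$ is Schur-finite. In any realization, $E(M^+)$ is purely even and $E(M^-)$ is purely odd. An odd derivation preserves both spaces, so it vanishes on $E(M)$, and hence everywhere.

Conversely, suppose that $M$ is Schur-finite and that no realization has a non-zero odd derivation. By Corollary~\ref{enough} there is a realization, say of dimension $(m|n)$. Take $\sigma$ as in Proposition~\ref{key}. Categorical traces are rational numbers, and can be computed as supertraces in any realization. Thus
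\[\operatorname{tr}(\sigma^j)=m-(-1)^jn\qquad(j\ge1).\]

Let $E'$ be another realization, of dimension $(m'|n')$. These traces show that the generalized eigenspaces of $E'(\sigma)$ for $1$ and $-1$ have superdimensions $m$ and $-n$. So $m'\ge m$ and $n'\ge n$. Exchanging the two realizations gives equality. Hence $E(\sigma)=\varepsilon$ for \emph{all} realizations $E$.

By Corollary~\ref{enough}, $\sigma^2-1$ is nilpotent. So there is a projector $p\in\Q[\sigma]$ congruent to $(1+\sigma)/2$ modulo $\sigma^2-1$. Let $M^+$ and $M^-$ be its image and kernel. Then $\bigwedge^{m+1}M^+$ and $\operatorname{Sym}^{n+1}M^-$ vanish in every realization, and are therefore zero. \qed

\begin{remark}
Homological motives are always Schur-finite. Applied to them, the theorem says that the even K\"unneth projector of $X$ is algebraic if and only if no realization of the homological motive of $X$ has a non-zero odd derivation.
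\end{remark}

\section{A consequence of the Lefschetz standard conjecture}\label{s2}

Let $Y$ be a connected smooth projective variety of dimension $d\ge1$. Let $H$ be a very ample line bundle, and $h=c_1(H)$. Put
\[e_k=\frac1{k!}\sum_{\tau\in\mathfrak S_k}\operatorname{sgn}(\tau)^{d+1}\,\tau .\]
On cohomology concentrated in degree $d$, this projector cuts out the usual $k$-th exterior power. We also regard $e_k$ as a cycle on $Y^k\times Y^k$. We write $h_i$ for the pull-back of $h$ from the $i$-th factor.

\begin{proposition}\label{rel}
Assume \textup{(B)}. For some $k$ we have $e_k\in\sum_{i=1}^{2k}h_i\cdot\CH^*(Y^{2k})$.
\end{proposition}

We use (B) only through the following consequence of Andr\'e's deformation theorem \cite[Th\'eor\`eme 0.5]{And}. In a smooth projective family over a connected base, a flat section of cohomology that is algebraic on one fibre is algebraic on every fibre.

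\subsection{Kummer motives}
We use the six operations on motives \cite{Ay,CD}. Let $e$ be a prime and $\chi$ a non-trivial character of $\mu_e$. For a unit $f$, let $\LL(f)$ be the $\chi$-part of the direct image of $\one$ under the cover $u^e=f$. For a smooth morphism $\pi\colon\UU\to S$, we call a motive $\LL$ on $\UU$ \emph{clean} if $\pi_!\LL\to\pi_*\LL$ is an isomorphism.

\begin{lemma}\label{clean}
Let $j\colon\UU\to\overline\UU$ be a compactification over $S$. Suppose that every boundary point has an \'etale local model with a $\mathbb G_m$-action over $S$ that fixes the point and preserves $\UU$. Suppose that the pull-back of $\LL$ under the action is $\mathcal K\boxtimes\LL$, where $\mathcal K$ is a non-trivial Kummer motive on $\mathbb G_m$. Then $j_!\LL=j_*\LL$, and so $\LL$ is clean.
\end{lemma}

\begin{proof}
By smooth base change, $j_*\LL$ has the same equivariance. Its restriction $\mathcal F$ to the fixed locus therefore satisfies $\one\boxtimes\mathcal F\simeq\mathcal K\boxtimes\mathcal F$. Push forward along $\mathbb G_m$. The right side gives zero, while the left side has $\mathcal F$ as a summand.
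\end{proof}

This applies to a relative normal crossing boundary with non-trivial monodromy around each branch.

Let $S$ be the spectrum of a field, or of the local ring of a smooth curve. For Kummer motives $\LL'$ on $\UU'$ and $\LL$ on $\UU$, adjunction identifies $\Hom(\pi'_!\LL',\pi_*\LL)$ with an isotypic part of the Chow group of the product of the two covers, in codimension $\dim(\UU'/S)$. In the clean case, morphisms between the motives $\pi_!\LL$ are therefore cycles on smooth $S$-schemes. They extend from the generic point by taking closures. Their restriction to the closed point depends only on their restriction to the generic point \cite[\S20.3]{Ful}. Over a field, $\pi_!\LL=\pi_*\LL$ has weight zero, so it is a Chow motive.

Fix general sections $\ell,G\in H^0(Y,H)$, and set
\[U=Y\setminus\{\ell=0\},\qquad w=\bigl|\chi_{\rm top}(U\setminus\{G=0\})\bigr|,\qquad k=w+1.\]
Take $K\ge2k$, and let $B=H^0(Y,H^K)$. For general $F\in B$, put $b=|\chi_{\rm top}(U\setminus\{F=0\})|$. We take $K$ so large that $b\ge k$. \emph{Only now} do we choose the prime $e>\max(b,K)$. Define
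\[V_F=H_c\bigl(U\setminus\{F=0\},\LL(F/\ell^K)\bigr),\qquad
W=H_c\bigl(U\setminus\{G=0\},\LL(G^K/\ell^K)\bigr),\]
where $H_c$ stands for $\pi_!$. Both are Chow motives by Lemma~\ref{clean}. By Artin vanishing their cohomology lies in degree $d$, with ranks $b$ and $w$. Let $V$ be the motive $V_F$ at the generic point of $B$.

\begin{lemma}\label{fr}
The algebra $\End(V^{\otimes k})$ over $\C(B)$ is spanned by permutations.
\end{lemma}

\begin{proof}
This algebra is a quotient of an isotypic part of $\CH^{dk}(T)$, where
\[T=\bigl\{(F,(x_i,u_i)_{i\le 2k})\ :\ x_i\in U,\ \ u_i^e=(F/\ell^K)(x_i)\ne0\bigr\}.\]
The character is $\chi$ on $k$ of the factors and $\chi^{-1}$ on the other $k$. Stratify $T$ by the partition that records which $x_i$ coincide.

Any $2k$ distinct points impose independent conditions on $H^K$. So each stratum is an affine bundle over the product of a stratum of $U^{2k}$ with one factor $\mathbb G_m\times\mu_e^{|I|-1}$ for each block $I$. The diagonal $\mu_e$ of a block acts by translation on $\mathbb G_m$, hence trivially on Chow groups. Since $e>k$, a stratum can contribute only if every block has as many factors of type $\chi$ as of type $\chi^{-1}$.

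Such a stratum has at most $k$ blocks, so its codimension is at least $dk$. Equality holds exactly for the perfect matchings, and these give the permutations. The localization sequence finishes the proof.
\end{proof}

\subsection{The determinant and its degeneration}

\begin{proposition}\label{W}
Assume \textup{(B)}. Then $e_k$ vanishes on $W^{\otimes k}$.
\end{proposition}

\begin{proof}
\emph{Step 1: an identity on the generic fibre.}
Over a dense open subset of $B$, the determinant of the cohomology of $V_F$ is a rank one local system. Its monodromy is finite by \cite[4.2.8]{DelH}. Fix a general $F_0$ and put $N=V_{F_0}^{\otimes b}$. On a cyclic cover of this open subset, the class of $e_b\in\End(N)$ extends to flat sections of $\Hom(N,V_F^{\otimes b})$ and of $\Hom(V_F^{\otimes b},N)$.

By (B), these sections come from morphisms
\[\omega\colon N\to V^{\otimes b},\qquad \omega'\colon V^{\otimes b}\to N\]
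at the generic point of the cover. After averaging, $\omega$ and $\omega'$ are Galois eigenvectors with inverse characters. Then $\omega\omega'$ is defined over $\C(B)$, and its cohomology class is $e_b$.

Let $\gamma\in\End(V^{\otimes k})$ be the partial trace of $\omega\omega'$ over the last $b-k$ factors. Lemma~\ref{fr} gives
\begin{equation}\label{gamma}
e_k\,\gamma\,e_k=c\,e_k
\end{equation}
for a scalar $c$. In cohomology, the partial trace of $e_b$ is $\pm\binom bk^{-1}e_k$, which is non-zero. So $c\neq0$.

\emph{Step 2: a degeneration.}
Consider $F_t=G^K+t^KF'$ with $F'\in B$ general. This curve meets the open set over which $\omega$, $\omega'$ and \eqref{gamma} spread out. Blow up $Y\times\mathbb A^1$ along $\{G=0\}\times\{0\}$. The special fibre is $D_0\cup D_1$, with $D_0=Y$. In the coordinate $z=G/t$ on $D_1\setminus D_0$, the strict transform of $\{F_t=0\}$ is given by $z^K+F'=0$. It is smooth over the base near $t=0$, transverse to $\{\ell=0\}$, and disjoint from $D_0$.

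Let $m$ be a multiple of $e$ and of the degree of the cover in Step 1. Take the compositum of that cover with $t=s^m$, and let $S$ be the spectrum of its local ring at a point over $t=0$. The inertia group $\mu_m$ acts on $S$. Pull the blow-up back to $S$, and remove $D_0\cap D_1$ and the two horizontal divisors. The result $\UU$ is smooth over $S$. Its special fibre is a disjoint union $U_0\sqcup U_1$, where $U_0=U\setminus\{G=0\}$.

The function $F_t/\ell^K$ has order $Km$ along $U_1$. So the cover $u^e=F_t/\ell^K$ extends to an \'etale cover of $\UU$, with coordinate $u/s^{Km/e}$ over $U_1$. Let $\LL$ be its $\chi$-part.

Along $D_0\cap D_1$ the local model is $xy=s^m$, and $\LL$ is the Kummer motive of $x^K$ times a factor independent of $x$ and $y$. The action $(x,y)\mapsto(\alpha x,\alpha^{-1}y)$ satisfies the hypothesis of Lemma~\ref{clean}, because $e\nmid K$. Along a horizontal divisor we scale its equation instead. Letting $\mathbb G_m$ act on one factor at a time, we see that all external products of copies of $\LL$ and $\LL^{-1}$ on fibre powers of $\UU/S$ are clean.

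It follows that $\mathcal V=\pi_!\LL$ is dualizable. Indeed, the map $\mathcal V\otimes\mathcal V^\vee\to\underline{\Hom}(\mathcal V,\mathcal V)$ is a twist of the cleanness map for $\LL\boxtimes\LL^{-1}$. The special fibre of $\mathcal V$ is
\[V_0=W\oplus W',\qquad W'=H_c(U_1,\LL).\]
The inertia group acts trivially on $W$. On $W'$ it acts by a character of order $e$, as the coordinate $u/s^{Km/e}$ shows.

\emph{Step 3: conclusion.}
Extend $\omega$ and $\omega'$ over $S$ as eigenvectors for $\mu_m$, and restrict to the closed point. Identity \eqref{gamma} continues to hold for the partial trace $\gamma_0$ of $\omega_0\omega_0'$.

Decompose $V_0^{\otimes b}$ according to the number of factors equal to $W$. Since $e>b$, inertia acts on these $b+1$ summands by distinct characters. Hence $\omega_0$ maps into just one of them. In cohomology its image is $\det W\otimes\det W'$, so this summand is the one with exactly $w$ factors $W$.

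Let $q\colon V_0^{\otimes k}\to W^{\otimes k}$ be the projection. As $k=w+1$, we have $(q\otimes\mathrm{id})\,\omega_0=0$, and so $q\gamma_0=0$. Since $q$ commutes with permutations, \eqref{gamma} yields $c\,e_kq=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{rel}]
Proposition~\ref{W} says that an isotypic component of the cycle $e_k$ vanishes on the $2k$-th power of the cover $u^e=G^K/\ell^K$ of $U\setminus\{G=0\}$. These covers form a smooth family as $G$ varies, so we may specialize to $G=\ell$. There the cover is trivial, and we obtain $e_k=0$ in $\CH^*(U^{2k})$.

This holds for general $\ell$, hence over the function field of $|H|$. Let $Y_\eta$ be the generic hyperplane section. By localization, $e_k$ is a sum of cycles pushed forward from the varieties $Y^{i-1}\times Y_\eta\times Y^{2k-i}$. The universal hyperplane section is a projective bundle over $Y$. So every cycle on one of these varieties is the restriction of a cycle on $Y^{2k}$, and its push-forward is $h_i$ times that cycle. A purely transcendental extension does not change Chow groups, so the relation holds over $\C$.
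\end{proof}

\subsection{Proof of Theorem~\ref{cond}}
By Theorem~\ref{main}, it suffices to prove that $\h(Y)$ is Schur-finite for every $Y$. We use induction on $d$, the case $d=0$ being clear. Schur-finiteness of mixed motives has the two-out-of-three property for distinguished triangles \cite{Maz}.

Take $G_t=\ell+tG'$ with $G'$ general, and put $Y'=\{\ell=0\}$ and $Y''=\{\ell=G'=0\}$. By Proposition~\ref{W}, the corresponding motive $W$ over $\C(t)$ is Schur-finite. Ayoub's nearby cycle functor $\Psi$ is monoidal \cite[\S3.5]{Ay}, so $\Psi W$ is Schur-finite as well.

To compute $\Psi W$, blow up $Y\times\mathbb A^1$ along $Y'\times\{0\}$. This gives a semistable model. With $z=\ell/t$ we have $G_t/\ell=(z+G')/z$, which is a unit equal to $1$ along the component $Y$. The formula for nearby cycles of a semistable model \cite[\S3.3]{Ay} gives a triangle
\[H_c(D^\circ,\LL)\longrightarrow\Psi W\longrightarrow H(U)\longrightarrow .\]
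Here $H(U)$ is the cohomological motive of $U$, and $D^\circ$ is the normal bundle of $Y'$ with the sections $z=0$ and $z=-G'$ removed.

Over $Y'\setminus Y''$, the variety $D^\circ$ is a product with $\mathbb A^1\setminus\{0,-1\}$, and $\LL$ comes from a rational cover of the second factor. Over $Y''$, it is a $\mathbb G_m$-bundle and $\LL$ is trivial. So the first term of the triangle is Schur-finite by induction. Therefore $H(U)$ is Schur-finite, and so is $\h(Y)$ by the Gysin triangle. \qed

\section{The motive of a double EPW sextic}

\subsection{A criterion}
In Proposition~\ref{rel}, the terms involving $h$ can sometimes be removed.

\begin{proposition}\label{crit}
Assume \textup{(B)}. Let $Y$ be smooth projective of even dimension, with a very ample class $h$. Suppose that multiplication by $h$ factors as
\[\h(Y)\xrightarrow{\ \alpha\ }N\xrightarrow{\ \beta\ }\h(Y)(1),\]
where $\bigwedge^{r+1}N=0$. Then some exterior power of $\h(Y)$ vanishes.
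\end{proposition}

\begin{proof}
As the dimension is even, $e_k$ is the antisymmetrizer. By Proposition~\ref{rel}, it is a sum of endomorphisms of $\h(Y)^{\otimes k}$, each of which either begins with $\alpha$ on one factor or ends with $\beta(-1)$ on one factor. Put $k'=k(2r+1)$, and expand
\[e_{k'}=e_{k'}\circ e_k^{\otimes(2r+1)}\circ e_{k'}.\]
In each term, the middle factor begins with $\alpha$ on at least $r+1$ factors, or ends with $\beta(-1)$ on at least $r+1$ factors. Such a term is zero, because $\alpha^{\otimes(r+1)}\circ e_{r+1}$ and $e_{r+1}\circ\beta^{\otimes(r+1)}$ factor through $\bigwedge^{r+1}N$.
\end{proof}

\subsection{Proof of Theorem~\ref{epw}}
We use two known results.
\begin{enumerate}[(i)]
\item A very general double EPW sextic is a moduli space of stable objects in the Kuznetsov component of a very general Gushel--Mukai fourfold $Y$ (Perry--Pertusi--Zhao \cite[\S5.4]{PPZ}).
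\item The motive of such a moduli space is a summand of a sum of Tate twists of motives of powers of $Y$. This is the theorem of B\"ulles \cite{Bul}, in the form given for K3 categories in \cite[\S1]{FLV}.
\end{enumerate}

The fourfold $Y$ is a quadric section $j\colon Y\hookrightarrow Z$ of a smooth hyperplane section $Z$ of $\mathrm{Gr}(2,5)$. The fivefold $Z$ has a cell decomposition, so $\h(Z)$ is a sum of Tate motives. Moreover $j^*j_*$ is multiplication by the very ample class $c_1(\mathcal O_Y(2))$. By Proposition~\ref{crit}, an exterior power of $\h(Y)$ vanishes.

This property passes to sums, tensor products, Tate twists and summands. So it holds for a very general double EPW sextic $X$. The Betti numbers of $X$ add up to $324$, whence $\bigwedge^{325}\h(X)=0$ \cite{Kim}. This is the vanishing of one cycle on $X^{650}$ that is defined on the whole family, so it specializes to every smooth double EPW sextic. The last assertion is Kimura's nilpotence theorem \cite{Kim}. \qed

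\begin{thebibliography}{OAI}
\bibitem[An]{And} Y. Andr\'e, Pour une th\'eorie inconditionnelle des motifs, Publ. Math. IH\'ES 83 (1996).
\bibitem[AK]{AK} Y. Andr\'e and B. Kahn, Nilpotence, radicaux et structures mono\"idales, with an appendix by P. O'Sullivan, Rend. Sem. Mat. Univ. Padova 108 (2002).
\bibitem[Ay1]{Ay} J. Ayoub, Les six op\'erations de Grothendieck et le formalisme des cycles \'evanescents dans le monde motivique, Ast\'erisque 314--315 (2007).
\bibitem[Ay2]{AyC} J. Ayoub, The motivic vanishing cycles and the conservation conjecture, in Algebraic cycles and motives, vol. 1, Cambridge Univ. Press, 2007.
\bibitem[BV]{BV} A. Beauville and C. Voisin, On the Chow ring of a K3 surface, J. Algebraic Geom. 13 (2004).
\bibitem[BR]{BR} A. Berele and A. Regev, Hook Young diagrams with applications to combinatorics and to representations of Lie superalgebras, Adv. Math. 64 (1987).
\bibitem[B\"u]{Bul} T.-H. B\"ulles, Motives of moduli spaces on K3 surfaces and of special cubic fourfolds, Manuscripta Math. 161 (2020).
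\bibitem[CD]{CD} D.-C. Cisinski and F. D\'eglise, Triangulated categories of mixed motives, Springer, 2019.
\bibitem[D1]{DelH} P. Deligne, Th\'eorie de Hodge II, Publ. Math. IH\'ES 40 (1971).
\bibitem[D2]{DelT} P. Deligne, Cat\'egories tensorielles, Mosc. Math. J. 2 (2002).
\bibitem[FLV]{FLV} L. Fu, R. Laterveer and Ch. Vial, The generalized Franchetta conjecture for some hyper-K\"ahler varieties, II, J. \'Ec. polytech. Math. 8 (2021).
\bibitem[Fu]{Ful} W. Fulton, Intersection theory, 2nd ed., Springer, 1998.
\bibitem[Go]{Gor} M. Gorelik, On the ghost centre of Lie superalgebras, Ann. Inst. Fourier 50 (2000).
\bibitem[Ja]{Jan} U. Jannsen, On finite-dimensional motives and Murre's conjecture, in Algebraic cycles and motives, vol. 2, Cambridge Univ. Press, 2007.
\bibitem[Ki]{Kim} S.-I. Kimura, Chow groups are finite dimensional, in some sense, Math. Ann. 331 (2005).
\bibitem[LV]{LV} R. Laterveer and Ch. Vial, Zero-cycles on double EPW sextics, arXiv:2004.07005.
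\bibitem[La]{Lau} G. Laumon, Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil, Publ. Math. IH\'ES 65 (1987).
\bibitem[Ma]{Maz} C. Mazza, Schur functors and motives, K-Theory 33 (2004).
\bibitem[MR]{MR} P. Montero and I. Rosas-Soto, Algebraic cycles on some Fano varieties. Part II: Hodge structures of level one, arXiv:2611.35061.
\bibitem[OAI]{OAI} OpenAI, Bloch's conjecture for surfaces with $p_g=0$, preprint, 2026.
\bibitem[OS]{OS} P. O'Sullivan, Super Tannakian hulls, arXiv:2012.15703.
\bibitem[PPZ]{PPZ} A. Perry, L. Pertusi and X. Zhao, Stability conditions and moduli spaces for Kuznetsov components of Gushel--Mukai varieties, Geom. Topol. 26 (2022).
\bibitem[Se]{Ser} A. Sergeev, The tensor algebra of the identity representation as a module over the Lie superalgebras $\mathfrak{Gl}(n,m)$ and $Q(n)$, Mat. Sb. 123 (1984).
\bibitem[Vo]{Voi} C. Voisin, The generalized Hodge and Bloch conjectures are equivalent for general complete intersections, Ann. Sci. \'ENS 46 (2013).
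\bibitem[Yi]{Yin} Q. Yin, Finite-dimensionality and cycles on powers of K3 surfaces, Comment. Math. Helv. 90 (2015).
\end{thebibliography}
\end{document}
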